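# The index theorem in equivariant differential K-theory for compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct equivariant differential K-theory for arbitrary smooth actions of compact Lie groups and prove that it is unique. We prove that the analytic push-forward, defined by equivariant eta forms, equals the topological push-forward, in both complex and real K-theory. A localization theorem for all compact Lie groups follows. The proof uses neither adiabatic limits nor the Bismut–Zhang embedding formula.

## 1. Introduction

### Previous results

**The theory.** Equivariant differential K-theory was constructed for finite groups by Szabo–Valentino [SV] and Ortiz [O]. For actions with finite stabilizers it is due to Bunke–Schick [BS2] and Liu [L3]. For general actions, Liu–Ma [LM1, LM3] use groups attached to a single element $g\in G$.

**Uniqueness.** For the trivial group this is a theorem of Bunke–Schick [BS1]. They expected their method to extend to finite groups [BS2]; on that case see also [Sc]. Liu [L3, §3.3] records equivariant uniqueness as an open question.

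**The index theorem.** For the trivial group, Freed and Lott [FL] proved that the analytic and topological indices agree. Their proof rests on the adiabatic limit theorem [BC, D] and the embedding formula [BZ]. For nonequivariant real K-theory see [Su]. Ortiz conjectured the analogue for finite groups when the base is a point. Liu proved functoriality and embedding formulas for equivariant eta forms when $G$ acts trivially on the base [L1, L2, L3]. He names a general equivariant Riemann–Roch theorem as the motivation for [L2].

**Localization.** Liu–Ma proved localization formulas for the circle [LM1] and for tori acting trivially on the base [LM3]. They use the embedding formula and their comparison theorem [LM2].

### Results

Let $G$ be any compact Lie group. We put no condition on stabilizers or on the action on the base. In §2 we define a complex $\Omega_G(M)$, built from the Cartan complexes of all fixed sets $M^g$. We then define a ring $\hat K_G(M)$ with a curvature map $R:\hat K_G(M)\to\Omega_G^{\rm ev}(M)$ and an exact sequence
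$$K_G^{-1}(M)\xrightarrow{\rm ch}\Omega_G^{\rm odd}(M)/\operatorname{im}d\xrightarrow{a}\hat K_G(M)\xrightarrow{I}K_G(M)\to0. \tag{1.1}$$

An *oriented family* $\pi:W\to B$ is an equivariant fibre bundle with closed even-dimensional fibres, whose vertical tangent bundle has an equivariant $\mathrm{Spin}^c$ structure with connection. Eta forms define $\pi_!:\hat K_G(W)\to\hat K_G(B)$ in §3. In §5, Thom classes define $j_!$ for oriented embeddings and a topological index $\operatorname{ind}^{\rm top}$, with no spectral analysis.

**Theorem A (index theorem).** Let $\pi:W\to B$ be an oriented family over a closed $G$-manifold.

1. If $\pi':W'\to B$ is another oriented family and $j:W\to W'$ is an oriented embedding over $B$, then $\pi'_!\,j_!=\pi_!$.
2. $\pi_!=\operatorname{ind}^{\rm top}$.
3. If $\rho:Z\to W$ is an oriented family, then $(\pi\rho)_!=\pi_!\rho_!$.
4. Any system of push-forwards satisfying (P1)–(P3) of §3, and sending $\sigma_!1$ to $1$ for every oriented section $\sigma$, agrees with $\pi_!$.

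The same holds in real K-theory for spin fibres of dimension divisible by 8.

Odd-dimensional fibres and eta invariants are treated in §7. The next two theorems concern complex K-theory.

For a conjugation-invariant set $\mathcal U\subset G$, define $\hat K_{\mathcal U}$ by keeping only the components $g\in\mathcal U$ of forms and inverting all virtual characters without zeros in $\mathcal U$.

**Theorem B (localization).** Let $j:W_0\to W$ be an oriented embedding of oriented families $\pi_0,\pi$ over a closed $G$-manifold $B$. Let $\mathcal U=\{g:W^g\subset W_0\}$. Then the Euler class $e=j^*j_!1$ is invertible in $\hat K_{\mathcal U}(W_0)$, and for $x\in\hat K_G(W)$,
$$\pi_!x=\pi_{0!}(e^{-1}j^*x)\quad\text{in }\hat K_{\mathcal U}(B).$$

**Theorem C (uniqueness).** Any two differential extensions of $K_G$ are uniquely isomorphic, both on all closed $G$-manifolds and on those with finite stabilizers. The isomorphism respects products. It extends uniquely to odd degree if the extensions have integration over $S^1$.

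The axioms are stated in §8. The finite-stabilizer case answers Liu's question.

An identity in $\hat K_G(B)$ determines the eta forms for all $g$, including their infinitesimal Taylor coefficients, up to the Chern character of one class in $K_G^{-1}(B)$. Unlike [L2, L3], we do not identify that class as a spectral flow.

The proof has two main steps. The first is an excision theorem for eta forms (§4). The second is a topological lemma: a natural linear invariant of families vanishes if it vanishes on the class of the diagonal (§6). This is a secondary version of the axiomatic method of Atiyah and Singer. The only deep analytic input is the local family index theorem.

## 2. The theory

All maps, metrics and connections are equivariant. Base manifolds are compact. They may have boundary, and corners arising from products with intervals. In §§2–6 we treat two cases together.

- In the *complex case*, $K_G$ is complex K-theory and $L_n=\mathrm{Spin}^c(n)$ with $n$ even.
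- In the *real case*, $K_G$ means $KO_G$ and $L_n=\mathrm{Spin}(n)$ with $8\mid n$.

A *bundle* is a complex, respectively real, $G$-vector bundle with metric and compatible connection. Chern characters are taken after complexification. The superscript "op" reverses a grading.

### Forms

Let $Z(g)$ be the centralizer of $g$, with Lie algebra $\mathfrak z(g)$. Put
$$\Omega_g(M)=\prod_{k\ge0}\big(S^k\mathfrak z(g)^*\otimes\Omega(M^g;\mathbb C)\big)^{Z(g)},\qquad \Omega_G(M)=\prod_{(g)}\Omega_g(M),$$
with the Cartan differential. The second product runs over conjugacy classes. The cohomology of $\Omega_g(M)$ is $\prod_kH^k_{Z(g)}(M^g;\mathbb C)$.

By [FHT], the Chern character identifies this cohomology with the completion at $g$ of complex equivariant K-theory with complex coefficients. So $\Omega_G$ is a de Rham model for equivariant K-theory. Our proofs do not use this fact.

We do not glue the components for different $g$ as in [BG], because fibre integration does not preserve the gluing condition. For the rotation of $S^2$, take an invariant 2-form of integral 1 supported away from the poles at $g=1$, and take $0$ at every $g\ne1$. This collection is glued, but its integral is discontinuous in $g$.

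A *test* for $(M,g)$ is a principal $Z(g)$-bundle $Q\to T$ with connection, together with an equivariant map $Q\to M^g$. The Chern–Weil map assigns to $\omega\in\Omega_g(M)$ a form on $T$. By Freed–Hopkins [FH, §7], this identifies $\Omega_g(M)$ with the assignments of forms to tests that are natural under pull-back.

Pulling back to $Q$ and dividing by $Z(g)$ turns a bundle or family over $M$ into one over $T$. It carries induced connections and a fibrewise action of $g$. Hence the usual $g$-equivariant Chern, Todd and transgression forms define elements of $\Omega_G(M)$, and identities between them can be checked on tests. This reduces all analysis to the case of trivial action on the base.

**Lemma 2.1.** If $\omega\in\Omega_G(M)$ is a uniform limit of exact forms on each compact test, then $\omega$ is exact.

*Proof.* On each compact test, $\omega$ is closed and has zero periods. Thus $\omega$ is closed, and its class vanishes on the finite-dimensional approximations of each Borel construction. So each homogeneous component of each $\omega_g$ is exact. Since $\Omega_G$ is a product, the primitives assemble. ∎

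### The groups

The group $\hat K_G(M)$ is generated by symbols $[E]$ for bundles and $a(\omega)$ for $\omega\in\Omega_G^{\rm odd}(M)/\operatorname{im}d$. Both symbols are additive, and we impose
$$[E,\nabla_1]-[E,\nabla_0]=a(\mathrm{CS}(\nabla_0,\nabla_1)).$$
Set $R[E]=\operatorname{ch}(E)$ and $Ra=d$. Tensor product and the rule $a(\omega)x=a(\omega R(x))$ make $\hat K_G(M)$ a ring.

The relations show that $a(\omega)=0$ exactly when $\omega=\mathrm{CS}(\nabla,u^*\nabla)$ for an automorphism $u$ of some bundle. By clutching, these forms are the Chern characters of $K_G^{-1}(M)$. This proves (1.1), since exactness at the other places is immediate.

The defining relation also gives the homotopy formula
$$x|_1-x|_0=a\Big(\int_0^1R(x)\Big),\qquad x\in\hat K_G(M\times[0,1]). \tag{2.1}$$
Write $\mathrm{Fl}(M)=\ker R$ for the *flat* classes. This functor is homotopy invariant, and $\mathrm{Fl}(M)$ is a $K_G(M)$-module.

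In the complex case, define $\hat K_G^{-1}(M)$ as the quotient of $\hat K_G(M\times S^1)$ by the pull-backs from $M$ and the classes $a(\nu)$ with $\int_{S^1}\nu$ exact. Denote the quotient map by $\int_{S^1}$. The maps $R,I,a$ descend by integration over $S^1$. The splitting $K_G^*(M\times S^1)=K_G^*(M)\oplus K_G^{*-1}(M)$ gives the odd analogue of (1.1).

## 3. The analytic push-forward

An *orientation* of a real $G$-vector bundle $N$ consists of an equivariant principal $L_n$-bundle $P$, a connection on $P$, and an isomorphism $P\times_{L_n}\mathbb R^n\cong N$. The Todd form $\mathrm{Td}(N)$ is, on tests, the Atiyah–Segal–Singer integrand $\mathrm{Td}_g$ of [L3, §2.4]. It has coefficients in the orientation line of $N^g$ and is multiplicative in $N$.

A family is oriented if its vertical tangent bundle $T^v\pi$ is. We put
$$\pi_*\omega=\Big(\int_{W^g/B^g}\mathrm{Td}_g(T^v\pi)\,\omega_g\Big)_g .$$

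Choose a horizontal distribution. Bismut's connection on $T^v\pi$, together with the given determinant connection in the complex case, defines a second connection $\nabla^{LC}$ on $P$.

For a graded bundle $E$ on $W$, let $H$ be the bundle over $B$ of fibrewise spinors with values in $E$. Let $D$ be the Dirac operator and
$$\mathbb B_u=uD+\nabla^H-\frac{c(\mathcal T)}{4u}$$
the Bismut superconnection, where $\mathcal T$ is the curvature of the horizontal distribution. We form $\mathbb B_u$ on each test. Bismut's connection for the family over a test is the induced one, by its formula in terms of horizontal Lie derivatives of the fibre metric.

For a superconnection $\mathbb A$, let $\operatorname{ch}(\mathbb A)$ be $\operatorname{Str}(ge^{-\mathbb A^2})$ with its degree $2k$ part multiplied by $(2\pi i)^{-k}$. For a path of superconnections, let $\mathrm{CS}$ be the transgression form, so that $d\,\mathrm{CS}=\operatorname{ch}(\text{end})-\operatorname{ch}(\text{start})$.

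We use the **local family index theorem** ([Bi], [BGV, Ch. 10], and [L1, §2] for the equivariant case). As $u\to0$,
$$\operatorname{ch}(\mathbb B_u)\to\int_{W^g/B^g}\mathrm{Td}_g(\nabla^{LC})\operatorname{ch}_g(E),$$
and the transgression integral converges at $u=0$.

We also use an elementary fact:

**(V)** If an invariant odd involution supercommutes with a superconnection, its Chern form vanishes. The same holds for the transgression of a path.

### Eta forms

A *perturbation* is an invariant, odd, self-adjoint family $A$ of operators on $H$ with the following regularity. In suitable local trivializations of the family, $A$ depends smoothly on the base point as a bounded operator on every Sobolev space.

If $D+A$ is invertible, we define, as in [L3],
$$\eta(A)=-\mathrm{CS}\big(\mathbb B_u+u\,h(u)A,\ 0<u<\infty\big).$$
Here $h=0$ near $0$ and $h=1$ for large $u$.

Convergence at infinity is standard. Expand the heat operator in its terms of positive form degree. Each term is a contour integral of $e^{-u^2z}$ against a product containing resolvents of $(D+A)^2$, over a contour in $\operatorname{Re}z\ge c>0$. After integration by parts in $z$, the integrand and its derivatives along the base are of trace class. This gives exponential decay.

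Thus $d\eta(A)$ is the local index form. By Stokes' theorem, $\eta(A)$ is unchanged modulo exact forms under either of the following operations:

- deforming $A$ while $D+A$ stays invertible;
- using any other piecewise smooth path $uD+rA+\nabla^H-b\,c(\mathcal T)$, with $u>0$, that starts as $\mathbb B_u$ at $u\to0$ and ends with $r=u\to\infty$ and $b$ constant.

### The index

Choose any perturbation $A$, for example $0$. Choose a bundle $F$ on $B$ and a map $s:F\to H^-$ such that
$$(D+A)^++s:H^+\oplus F\to H^-$$
is onto. By Peter–Weyl and compactness, a finite-dimensional invariant space of sections over $W$ provides such an $F$. Give the kernel bundle $\mathcal K$ a connection.

Regard $F\oplus\mathcal K^{\rm op}$ as a family with zero-dimensional fibres. The isomorphism
$$\big((D+A)^++s,\ \mathrm{pr}_{\mathcal K}\big):H^+\oplus F\to H^-\oplus\mathcal K$$
and its adjoint form an invertible operator $D+\tilde A$. Following [FL], set
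$$\operatorname{ind}(E)=[\mathcal K]-[F]+a(\eta(\tilde A)). \tag{3.1}$$
Its curvature is the local index form.

This class is independent of the choices. A deformation of $A$, $s$ or the connections on $F,\mathcal K$ gives a class on $B\times[0,1]$ whose curvature is pulled back from $B$, so (2.1) applies. Adding to $F$ a summand on which $s=0$ changes nothing, by (V). These operations connect any two choices: first enlarge $s$ until it works for all $tA$, then deform $A$ to $0$, and finally compare $s_0$ and $s_1$ through $s_0\oplus s_1$. In particular,
$$\operatorname{ind}(E)=a(\eta(A))\quad\text{if $D+A$ is invertible.} \tag{3.2}$$

The index is additive. Taking $A$ to be the swap and using (V) gives $\operatorname{ind}(E\oplus E^{\rm op})=0$.

Let $\widetilde{\mathrm{Td}}$ be the transgression from $\nabla^{LC}$ to the connection of the orientation. Define
$$\pi_!\big([E]+a(\omega)\big)=\operatorname{ind}(E)+a\Big(\int\widetilde{\mathrm{Td}}\,\operatorname{ch}(E)+\pi_*\omega\Big).$$
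The curvature of this class is $\pi_*(\operatorname{ch}E+d\omega)$. Apply (2.1) to paths of connections on $E$ and to paths of horizontal distributions. This shows that $\pi_!$ is well defined and independent of the horizontal distribution. For the identity map, (V) gives $\mathrm{id}_!=\mathrm{id}$.

**Proposition 3.1.**

- **(P1)** $\pi_!$ commutes with base change.
- **(P2)** $R\pi_!=\pi_*R$ and $\pi_!a=a\pi_*$.
- **(P3)** $\pi_!(\pi^*y\cdot x)=y\cdot\pi_!x$.
- **(P4)** Deforming the orientation changes $\pi_!x$ by $a(\int\widetilde{\mathrm{Td}}\,R(x))$, where $\widetilde{\mathrm{Td}}$ is the transgression of the deformation. Deforming only the isomorphism with $T^v\pi$ changes nothing.
- **(P5)** Let $L$ be a compact Lie group. Let $Z$ be a closed $L$-manifold, oriented in the above sense with its Levi-Civita connection, and let $E$ be a graded $L$-bundle on $Z$. Let $P\to B$ be an equivariant principal $L$-bundle with connection. For the associated family $P\times_LZ$ with the induced data,
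$$\pi_![P\times_LE]=[P\times_L\operatorname{ind}_L D].$$

*Proof.* (P1) and (P2) hold by construction, and (P4) follows from (2.1). For (P3), twisting all data by a bundle from $B$ multiplies $\eta$ by its Chern form. The cases involving $a$ follow from (P2).

For (P5), choose $F$ and $s$ equivariantly on the single manifold $Z$, and take the associated data. Then $D$ and $\tilde A$ are parallel, and $[\nabla^H,c(\mathcal T)]=0$ by the Bianchi identity. So on a test, forms on $T$ enter the integrand of $\eta$ only through the curvature 2-form of $P$ (compare [Go]). As $\eta$ has odd degree, it vanishes. Now use (3.1). ∎

## 4. Excision

A *cycle* on an invariant open set $U\subset W$ is a graded bundle $E$ on $U$ with an odd, self-adjoint, parallel involution $v$ defined outside a compact set $\Lambda\subset U$.

An *extension* of the cycle is a graded bundle $\tilde E$ on $W$ with such an involution $\tilde v$ on $W\setminus\Lambda$. We require that, on a neighbourhood of $\Lambda$, we have $\tilde E=E\oplus F$ and $\tilde v=v\oplus v_F$, with $v_F$ a parallel involution on that whole neighbourhood.

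Extensions exist. Near $\Lambda$, add to $E^+$ and $E^-$ a complement of $E^-$ in a product bundle. Extend the product bundle over $W$ with some connection, and glue the even part to it by $v\oplus1$. By (V), $\operatorname{ch}\tilde E$ is $\operatorname{ch}E$ extended by zero.

**Theorem 4.1.** Let $\pi_i:W_i\to B$, $i=1,2$, be oriented families that share an open set $U$, with the same projection and orientation on $U$. Let $E_i$ be extensions to $W_i$ of one cycle on $U$. Then $\pi_{1!}[E_1]=\pi_{2!}[E_2]$.

The rotation used below is modelled on Bunke's proof of the relative index theorem [Bu].

We need an estimate of Getzler–Szenes type [GS]. For a self-adjoint operator $\Delta\ge0$, put $|Y|=\|Y(1+\Delta)^{-1/2}\|$. Then
$$\Big\|\int_{s_0+\dots+s_k=1}e^{-s_0\Delta}Y_1e^{-s_1\Delta}\cdots Y_ke^{-s_k\Delta}\Big\|_1\le\frac{C^k}{\Gamma(k/2+1)}\operatorname{Tr}(e^{-\Delta/2})\prod_i|Y_i|. \tag{4.1}$$
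To prove it, split each heat factor in half. Use $\|Y_ie^{-s_i\Delta/2}\|\le Cs_i^{-1/2}|Y_i|$ on one half and Hölder's inequality on the remaining halves. Then integrate $\prod s_i^{-1/2}$ over the simplex.

*Proof of Theorem 4.1.* Shrink $U$ and choose the horizontal distributions so that they agree on $U$ and $E_i=E\oplus F_i$ there. The $\widetilde{\mathrm{Td}}$ terms then agree. It remains to show that $E_1\sqcup E_2^{\rm op}$ on $W_1\sqcup W_2$ has index zero in $\hat K_G(B)$.

**Step 1: an invertible perturbation.** Identify sections over the two copies of $U$ with spinors on one copy, with values in
$$(E\hat\otimes\mathbb C^{1|1})\oplus F,\qquad F=F_1\oplus F_2^{\rm op}.$$
Let $\sigma_1,\sigma_2$ be anticommuting odd self-adjoint involutions of $\mathbb C^{1|1}$, with $\sigma_1$ real. Choose an invariant function $\alpha\in C_c^\infty(U)$ equal to $\pi/2$ near $\Lambda$. Define
$$S=(\cos\alpha\;v+\sin\alpha\;\sigma_1)\oplus v_F\quad\text{over }U,$$
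and $S=\tilde v_1\sqcup\tilde v_2$ outside $\operatorname{supp}\alpha$.

Then $S$ is an odd self-adjoint involution, real in the real case. It is a perturbation, as one sees by trivializing both families by horizontal transport. The supercommutator $[D,S]=c(d\alpha)\,\partial_\alpha S$ is bounded. Hence for large $\kappa$,
$$(D+\kappa S)^2\ge D^2+\kappa^2/2. \tag{4.2}$$
By (3.2), it suffices to show that $\eta(\kappa S)$ is exact. Its class modulo exact forms is independent of large $\kappa$.

**Step 2: the path.** Fix a compact test $T$ and $0<u\le1$. Compute $\eta(\kappa S)$ along three pieces:

1. $\mathbb B_{u'}$ for $0<u'\le u$;
2. $\mathbb B_u+rS$ for $0\le r\le u\kappa$;
3. $\lambda(D+\kappa S)+\nabla^H-c(\mathcal T)/4u$ for $\lambda\ge u$.

The first contribution tends to $0$ as $u\to0$, because the transgression integral converges at $0$.

For the third, apply (4.1) with $\Delta=\lambda^2(D+\kappa S)^2$. The expansion is finite, and all inserted operators have order at most one. By (4.2), the integrand is bounded by a polynomial in $\lambda,\kappa$ times $e^{-\lambda^2\kappa^2/4}$, with constants depending on $u$. So this contribution tends to $0$ as $\kappa\to\infty$ for fixed $u$.

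Up to normalization, the integrand of the second piece is
$$e^{-r^2}\operatorname{Str}(gSe^{-\mathcal F}),\qquad \mathcal F=\mathbb B_u^2+r[\mathbb B_u,S].$$
We claim that there are $C,m$, independent of $u$ and $r$, with
$$|\operatorname{Str}(gSe^{-\mathcal F})|\le Cu^{-m}(1+r)^m\exp\big(C(1+ur)^2-1/u\big). \tag{4.3}$$
Given this, the second contribution tends to $0$ as $u\to0$, uniformly in $\kappa$. Lemma 2.1 then finishes the proof.

**Step 3: local symmetry.** Choose an invariant $\chi\in C_c^\infty(U\setminus\Lambda)$ with values in $[0,1]$ and equal to $1$ near $\operatorname{supp}d\alpha$. Put it on both copies of $U$. All functions below are smooth functions of $\chi$, so they commute with $S$ and $g$.

On each of the open sets $\{\chi>0\}$ and $\{\chi<1\}$ there is a parallel odd involution $J$ that anticommutes with $S$. With $\varepsilon$ the grading of the twisting bundle, take $J=\sigma_2\oplus i\varepsilon v_F$ on the first set and $J=i\varepsilon S$ on the second.

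Let $\varphi$ be a member of a partition of unity subordinate to this cover. Choose $\psi$ supported in the same open set and equal to $1$ near $\operatorname{supp}\varphi$. Put $J'=\psi J$. Since $\varphi=\varphi J'^2$ and $J'S=-SJ'$, cyclicity of the supertrace gives
$$2\operatorname{Str}(g\varphi Se^{-\mathcal F})=\operatorname{Str}\big(gJ'S\varphi\,[e^{-\mathcal F},J']\big). \tag{4.4}$$
Moreover,
$$[e^{-\mathcal F},J']=-\int_0^1e^{-s\mathcal F}\,Y\,e^{-(1-s)\mathcal F}ds,\qquad Y=[\mathcal F,J']=\big[\mathbb B_u+rS,\,[\mathbb B_u,\psi]J\big].$$
The operator $Y$ has order one and is supported in $\operatorname{supp}d\psi$, which is disjoint from $\operatorname{supp}\varphi$.

**Step 4: off-diagonal decay.** Choose $f$ equal to $0$ on $\operatorname{supp}\varphi$ and to $-1$ near $\operatorname{supp}d\psi$. Put $\mathcal F_f=e^{f/u}\mathcal Fe^{-f/u}$. Then
$$\varphi\, e^{-s\mathcal F}Y=e^{-1/u}\,\varphi\, e^{-s\mathcal F_f}Y.$$
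The part of $\mathcal F_f$ of form degree zero is $(uD-c(df))^2+ur[D,S]$.

Take $\Delta=u^2D^2$. Both $\mathcal F$ and $\mathcal F_f$ have the form $\Delta+\mathcal V+\mathcal N$, where $\mathcal N$ has positive form degree and
$$|\mathcal V|\le C(1+ur).$$
The norms $|\mathcal N|$ and $|Y|$ are bounded by polynomials in $u^{-1}$ and $r$.

Expand both heat operators around $\Delta$. There are at most $3^k$ terms with $k$ insertions. Each nonzero term contains $Y$ once and $\mathcal N$ at most $\dim T$ times. Apply (4.1), using that $\operatorname{Tr}e^{-\Delta/2}$ grows polynomially in $u^{-1}$ and that $\sum_kx^k/\Gamma(k/2+1)\le Ce^{Cx^2}$. This bounds (4.4) by the right side of (4.3). Summing over $\varphi$ proves the claim. ∎

Taking $W_1=W_2=B$ shows that the class of an extension depends only on the cycle. We denote it by $[E]$.

## 5. Thom classes and the topological index

Let $\beta_n$ be the $L_n$-equivariant Bott cycle on $\mathbb R^n$. Its fibre is the dual spinor module, and $v$ is normalized Clifford multiplication. Choose an invariant connection making $v$ parallel outside the unit ball.

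Give $S^n=\mathbb R^n\cup\{\infty\}$ an invariant metric that is Euclidean on the ball of radius 2. Let $\tilde\beta_n$ be an equivariant extension of $\beta_n$. By Atiyah [A], in both cases $\beta_n$ gives the Thom isomorphism, and with the standard grading the Dirac operator twisted by $\tilde\beta_n$ has equivariant index $1$.

For an oriented bundle $p:N\to W$, the associated bundle construction gives a cycle $\beta_N$ and an oriented sphere bundle $\bar p:\Sigma(N)\to W$. It also gives a class $b_N=[\tilde\beta_N]$ on $\Sigma(N)$. By (P5) and (P2),
$$\bar p_!b_N=1,\qquad \bar p_*R(b_N)=1. \tag{5.1}$$

Let $j:W\to W'$ be an embedding of oriented families over $B$. Suppose a tubular neighbourhood over $B$ is identified with an oriented bundle $N$. The connection on $N$ gives an isomorphism
$$T^v\pi'|_N\cong p^*(T^v\pi\oplus N).$$
We call $j$ *oriented* if this is lifted to an isomorphism of oriented bundles near the unit disc bundle.

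Every embedding becomes oriented after a deformation of the orientation of $\pi'$. Indeed, $N$ has an $L_n$-structure by the two-out-of-three property, and the neighbourhood retracts onto $W$. The effect of this deformation is given by (P4).

Define
$$j_!\big([E]+a(\omega)\big)=[p^*E\otimes\beta_N]+a(p^*\omega\,\operatorname{ch}\beta_N).$$
This is well defined by (2.1), and it lifts the Gysin map.

Choose an embedding $\iota:W\to V$ in a representation given by a homomorphism $G\to L_k$. For example, embed $W$ in any representation $V_0$ and take $V=V_0\otimes\mathbb H^2$. Let $q:B\times S^V\to B$ be the projection and let $j=(\pi,\iota)$. Let $\widetilde{\mathrm{Td}}$ be the transgression from the standard orientation of $q$ to one that makes $j$ oriented.

By Bott periodicity and (1.1), we can write $j_!x=q^*y\cdot b_V+a(\omega)$. Define
$$\operatorname{ind}^{\rm top}(x)=y+a\Big(q_*\omega+\int\widetilde{\mathrm{Td}}\,R(j_!x)\Big).$$
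This involves only finite-dimensional bundles and Chern–Weil theory. By (P2)–(P4) and (5.1), it equals the push-forward of $j_!x$ for the deformed orientation. Therefore Theorem A(1) implies A(2), including independence of all choices.

## 6. Proof of Theorem A

For a compact $G$-manifold $Y$ over $B$, write $W_Y=Y\times_BW$. For $Y=W$, let $\Delta:W\to W_W$ be the diagonal section. In the next lemma, all Gysin maps are those of topological K-theory.

**Lemma 6.1.** Let $\pi:W\to B$ be an oriented family with $B$ closed. Let
$$\delta_Y:K_G(W_Y)\to\mathrm{Fl}(Y)$$
be $K_G(Y)$-linear maps, natural for maps over $B$. If $\delta_W(\Delta_!1)=0$, then $\delta_B=0$.

*Proof.* Embed $W$ in $Y=B\times S^V$ by $(\pi,\iota)$, with tubular neighbourhood $N$ over $B$. Remove from $Y\times[-2,2]$ the open unit ball bundle of $N\oplus\mathbb R$. The result is a manifold $M$ over $B$. Its boundary consists of $Y_\pm=Y\times\{\pm2\}$ and a sphere bundle $\Sigma\to W$.

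*Claim: the restriction $\mathrm{Fl}(M)\to\mathrm{Fl}(Y_-)\oplus\mathrm{Fl}(\Sigma)$ is injective.*

Put $M_0=Y_-\cup(W\times[-2,-1])\cup\Sigma$. After the ball bundle is put back, both $M$ and $M_0$ deformation retract onto $Y_-$. So $h(M,M_0)=0$ for every $G$-cohomology theory $h$. Restriction therefore gives an isomorphism
$$h(M,Y_-)\cong h(\Sigma,W\times\{-1\}). \tag{6.1}$$
These groups are direct summands of $h(M)$ and $h(\Sigma)$, split off by the projections to $Y$ and $W$. We apply this to $K_G^*$ and to the cohomology of $\Omega_G$.

Suppose a flat class $\xi$ vanishes on $Y_-$ and on $\Sigma$. By (6.1), $I(\xi)=0$. So $\xi=a(\omega)$ with $\omega$ closed. On $Y_-$ and on $\Sigma$, the class of $\omega$ is a Chern character. Subtracting a Chern character pulled back from $Y$, we may assume that $[\omega]$ lies in the relative summand. Its restriction to $\Sigma$ is then the Chern character of a class in the relative summand of $K_G^{-1}(\Sigma)$. By (6.1), $[\omega]$ is itself a Chern character, so $\xi=0$. This proves the claim.

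Now let $x\in K_G(W)$ and $z=\Delta_!x\in K_G(W_W)$. By linearity,
$$\delta_W(z)=x\cdot\delta_W(\Delta_!1)=0.$$
The submanifold $W\times[1,2]\subset M$ has normal bundle $N$ and meets the boundary transversally. Let $\tilde z\in K_G(W_M)$ be the Gysin image of the pull-back of $z$ under $W_W\times[1,2]\to W_M$.

Over $Y_-$, the class $\tilde z$ is zero. Over $\Sigma$, it is the pull-back of $z$ times the Thom class of the north pole section. That Thom class belongs to $K_G(\Sigma)$. By linearity and naturality, $\delta_M(\tilde z)$ vanishes on $Y_-$ and on $\Sigma$. By the claim, it also vanishes on $Y_+$.

Over $Y_+$ the total space is $W\times S^V$. There $\tilde z$ is the Gysin image of $x$ under the graph $w\mapsto(w,\iota(w))$. The graph is isotopic in $W\times V$ to the zero section. By the Thom isomorphism, as $x$ varies these images run through all classes $y\boxtimes I(b_V)$ with $y\in K_G(W)$. Thus
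$$q^*\delta_B(y)\cdot b_V=0$$
for every $y$. Applying $q_!$ and using (P3) and (5.1) gives $\delta_B(y)=0$. ∎

**Proof of A(1).** By Theorem 4.1 we may replace $W'$ by $\Sigma(N)$, oriented over $B$ by $\bar p^*T^v\pi\oplus T^v\bar p$. After base change to $Y$, put
$$\delta_Y(x)=(\pi\bar p)_!(\bar p^*x\cdot b_N)-\pi_!x.$$
By (P2), (5.1) and Fubini's theorem, $R\delta_Y=0$ and $\delta_Ya=0$. So $\delta_Y$ is a map $K_G(W_Y)\to\mathrm{Fl}(Y)$. It is natural and linear by (P1) and (P3). Since it is flat, (2.1) shows that it is unchanged when the orientations of $T^v\pi$ and $N$ are deformed.

Let $Y=W$, and let $\sigma$ be the diagonal section. Identify a tubular neighbourhood of $\sigma(Y)$ with $N_0=\sigma^*T^v\pi$. Deform both orientations so that they are pulled back from $Y$ on the disc bundle $U\subset N_0$ of radius 2. Let $E$ be an extension of $\beta_{N_0}$ to $W_Y$. It represents $\Delta_!1$.

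By Theorem 4.1, $\pi_![E]$ can be computed on $\Sigma(N_0)$. By (5.1) it equals $1$.

The bundle $\bar p^*E\,\hat\otimes\,\tilde\beta_N$, with the involution coming from $E$, extends a cycle on
$$\bar p^{-1}(U)=U\times_Y\Sigma(\sigma^*N).$$
By Theorem 4.1, its push-forward can be computed on $\Sigma(N_0)\times_Y\Sigma(\sigma^*N)$. This is an associated family with fibre $S^n\times S^m$ and twisting bundle $\tilde\beta_n\boxtimes\tilde\beta_m$. By (P5) the push-forward is $1\cdot1=1$.

Hence $\delta_W(\Delta_!1)=0$, and Lemma 6.1 gives $\delta_B=0$. ∎

**Proof of A(3).** Orient $\pi\rho$ by $\rho^*T^v\pi\oplus T^v\rho$. The choice of splitting is irrelevant by (P4). The defect $d_\rho=(\pi\rho)_!-\pi_!\rho_!$ is flat and vanishes on forms. It is invariant under deformations of the orientations.

Embed $j:Z\to W\times S^V$ over $W$, and let $q$ be the projection to $W$. Applying A(1) over $W$ and over $B$ gives $d_\rho(x)=d_q(j_!x)$. By Bott periodicity, $I(j_!x)=I(i_!y)$ for some $y$, where $i$ is the zero section. The same argument applied to $i$ gives $d_q(i_!y)=d_{\rm id}(y)=0$. ∎

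**Proof of A(4).** By (P1)–(P3), the difference of two such systems defines maps $\delta_Y$ as in Lemma 6.1. It is invariant under deformations of the orientation, so we may assume that the diagonal section is oriented. The normalization, which $\pi_!$ satisfies by A(1), gives $\delta_W(\Delta_!1)=0$. Now apply Lemma 6.1. ∎

## 7. Eta invariants and localization

From here on, K-theory is complex.

### Odd-dimensional fibres

Let $\mathcal P$ be the Poincaré bundle on $S^1_\theta\times S^1_t$, with connection $d+2\pi i\theta\,dt$. Choose orientations so that $\int c_1(\mathcal P)=1$. For a $\mathrm{Spin}^c$ family with odd-dimensional fibres, put
$$\pi_!x=\int_{S^1_\theta}(\pi\times\mathrm{pr}_\theta)_!(x\boxtimes[\mathcal P])\in\hat K_G^{-1}(B).$$
Theorem A(1) for these families follows by taking the product with the torus. The same applies to Theorem B.

Suppose the orientation uses $\nabla^{LC}$ and $D+A$ is invertible, where $A$ is now an ungraded self-adjoint perturbation. Then
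$$\pi_![E]=a(\eta(A)), \tag{7.1}$$
where $\eta(A)$ is the eta form of [L3] for odd fibres.

To see this, let $\mathbb A_u$ be the path defining $\eta(A)$, and expand in Fourier modes in $t$. The path for the even family becomes
$$\bigoplus_{k\in\mathbb Z}\big(\mathbb A_u+2\pi u(k+\theta)\sigma\big),$$
where $\sigma$ is an additional Clifford generator. Summing over $k$ and integrating over $\theta\in[0,1]$ amounts to integrating $\operatorname{ch}(\mathbb A_u+\lambda\sigma)$ over $\lambda\in\mathbb R$, as a form in all variables including $u$. This Gaussian integral is the odd Chern form of $\mathbb A_u$, with the normalization $\pi^{-1/2}(2\pi i)^{-(l-1)/2}$ in degree $l$ used in [L3]. So (7.1) follows from (3.2).

Let $Z$ be a closed odd-dimensional $\mathrm{Spin}^c$ $G$-manifold with a bundle $E$. Put
$$\xi=\eta(\mathrm{pr}_{\ker D})\in\Omega_G(\mathrm{pt}).$$
The constant term of $\xi_g$ is the reduced equivariant eta invariant $\frac12(\eta_g(D)+\operatorname{tr}g|_{\ker D})$ [L3, Remark 2.20]. The higher terms are infinitesimal eta invariants in the sense of [Go].

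Take an oriented embedding $j:Z\to V\oplus\mathbb R\subset S^{V\oplus\mathbb R}$, with $V$ a complex representation. The compactly supported group $K_{G,c}(V\oplus\mathbb R)=K_G^{-1}(\mathrm{pt})$ is zero. So the two bundles representing $j_![E]$ are stably isomorphic, and $j_![E]=a(\omega)$ for their Chern–Simons form $\omega$. Theorem A(1) and (7.1) now give the following.

**Corollary 7.1.** There is one virtual character $\chi\in R(G)$ such that, for every $g\in G$,
$$\xi_g=\int_{(S^{V\oplus\mathbb R})^g}\mathrm{Td}_g\,\omega_g+\operatorname{ch}_g(\chi)$$
as formal power series on $\mathfrak z(g)$.

For finite $G$ this is the formula conjectured in [O], with the topological push-forward built from the Thom classes of §5.

### Proof of Theorem B

Let $\mathcal S$ be the set of virtual characters without zeros in $\mathcal U$. They act invertibly on $\Omega_g$ for $g\in\mathcal U$. Hence (1.1) holds for $\hat K_{\mathcal U}$, with $\mathcal S^{-1}K_G^*$ and $\prod_{(g)\subset\mathcal U}\Omega_g$. All our push-forwards pass to $\hat K_{\mathcal U}$.

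Let $H$ be the stabilizer of a point of $W\setminus W_0$. No conjugate of $H$ meets $\mathcal U$. By [AS, §1], for each conjugacy class missing $H$ there is an element of $\ker(R(G)\to R(H))$ that is nonzero on that class. This ideal has finitely many generators $\chi_i$, since $R(G)$ is Noetherian [Se]. Thus $\sum\chi_i\bar\chi_i$ lies in $\mathcal S$ and restricts to zero on $H$.

The slice theorem and Mayer–Vietoris now give
$$\mathcal S^{-1}K_G^*(W,W_0)=0,\qquad \mathcal S^{-1}K_G^*(S(N))=0,$$
where $S(N)$ is the unit sphere bundle of the normal bundle.

By the first identity, $j^*$ is an isomorphism on localized K-theory. It is the identity on forms. So it is an isomorphism on $\hat K_{\mathcal U}$, by the five lemma.

By the second identity and the Gysin sequence, $I(e)$ is a unit. For $g\in\mathcal U$, the degree-zero part of $R(e)_g$ has absolute value $\det(1-g|_N)^{1/2}\ne0$. So $R(e)$ is a unit too. Choose $e'$ with $ee'=1+a(\nu)$. Then $e'-a(R(e)^{-1}\nu)$ is inverse to $e$.

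Finally, $j^*j_!y=ey$, so $x=j_!(e^{-1}j^*x)$. Apply Theorem A(1). ∎

For a torus acting trivially on $B$ and $W_0=W^G$, setting the Lie algebra variable to zero gives the K-theoretic localization formula of [LM3]. Here it holds for all $g\in\mathcal U$ at once, without the comparison theorem [LM2].

## 8. Uniqueness

We consider two settings.

- **(I)** All closed $G$-manifolds, with forms $\mathcal A=\Omega_G$.
- **(II)** Closed $G$-manifolds with finite stabilizers. Here $\mathcal A(M)$ is the sum over $(g)$ of the $Z(g)$-basic forms on $M^g$, or its real subcomplex defined by $\omega_{g^{-1}}=\bar\omega_g$. Connections are basic.

Liu [L3] writes invariant forms in setting (II). When $\dim G>0$, the basic forms are the ones that compute K-theory. The proof below works for either reading.

A *differential extension* is a functor $\check K$ to abelian groups with natural maps $R,I,a$ such that $Ra=d$, $[R]=\operatorname{ch}\circ I$, and (1.1) is exact with $\mathcal A$ in place of $\Omega_G$. Isomorphisms must commute with $R,I,a$. A product must be natural, make $R$ and $I$ multiplicative, and satisfy $a(\omega)x=a(\omega R(x))$.

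The construction of §2 gives an extension $\hat K$ in each setting. We compare $\check K$ with $\hat K$ by the universal bundle method of [BS1]. The extra difficulty in (II) is that Grassmannians have infinite stabilizers.

Let $\mathrm{Gr}(V)$ be the union of all Grassmannians of a representation $V$. Let $V_{\rm fin}\subset V$ be the open set of points with finite stabilizer. Finitely many maps from closed $G$-manifolds to an open $G$-manifold factor simultaneously through a closed $G$-manifold with no new stabilizers. Indeed, take the double of a compact invariant neighbourhood of their images, with a smoothed folding map.

**Lemma 8.1.** Any finite collection of vector bundles on $M$ is pulled back along a map $f:M\to M'$, with $M'$ in the same setting, such that $f^*=0$ on $H^{\rm odd}(\mathcal A(M'))$.

*Proof.* The bundles are pulled back from a product $\mathcal G$ of Grassmannians. Each $\mathcal G^g$ is a union of products of Grassmannians. Hence $H^{\rm odd}_{Z(g)}(\mathcal G^g;\mathbb C)=0$, which settles (I).

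In (II), embed $M$ in a representation $V$. Then
$$M\subset V_{\rm fin}\subset(V^l)_{\rm fin},\qquad l=\dim M+3.$$
Only finitely many classes $(g)$ have $M^g\ne\emptyset$. For each of them, the points of $V^g$ with infinite stabilizer form a proper real algebraic subset. The complement of $(V^l)^g_{\rm fin}$ in $(V^g)^l$ is algebraic and lies in the $l$-th power of that subset. It therefore has codimension at least $l$, so $(V^l)^g_{\rm fin}$ is $(l-2)$-connected.

It follows that the $Z(g)$-equivariant homology of $(\mathcal G\times(V^l)_{\rm fin})^g$, with complex coefficients, vanishes in odd degrees at most $\dim M$. The equivariant homology of $M^g$ is finite-dimensional and vanishes above degree $\dim M$. So its odd part already dies in some compact invariant neighbourhood of the image of $M$. Take $M'$ to be the double of that neighbourhood, and dualize. ∎

**Proof of Theorem C.** Call $y\in\check K(M)$ a *lift* of a bundle $E$ if $I(y)=[E]$ and $R(y)=\operatorname{ch}E$. Lifts exist, and any two differ by an element of $a(H^{\rm odd}(\mathcal A(M)))$.

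Choose $f:M\to M'$ and $E\cong f^*E'$ as in Lemma 8.1. Choose a connection $\nabla'$ and a lift $y$ for $E'$. Put
$$c(E,\nabla)=f^*y+a(\mathrm{CS}(f^*\nabla',\nabla)).$$
This is independent of $y$ and $\nabla'$, because $f^*$ kills odd cohomology.

We show that it is independent of $f$ and $E'$. Given two choices $f_i:M\to M_i$, embed $E_i'$ in $M_i\times V_i$. In setting (II), also embed $M_i$ in $V_i$. With $V=V_1\oplus V_2$, we obtain classifying maps $h_i$ from $M_i$ to $\mathrm{Gr}(V)$, or to $\mathrm{Gr}(V)\times V_{\rm fin}$ in (II).

Combining the two embeddings with coefficients $\cos t$ and $\sin t$ gives a homotopy from $h_1f_1$ to $h_2f_2$, covered by bundle maps from $E$. Traverse it back and forth to get a map $h$ on $M\times S^1$. Factor $h_1,h_2,h$ through one closed manifold in our setting. Choose a lift of the tautological bundle there, and use its pull-backs on $M_1$ and $M_2$.

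The two candidates for $c(E,\nabla)$ are now the restrictions, to two slices, of one lift of $\mathrm{pr}^*(E,\nabla)$ on $M\times S^1$. That lift is a pull-back from $M$ plus $a(\nu)$ with $\nu$ closed. So its restrictions to the slices agree.

The class $c$ is natural, since the condition in Lemma 8.1 is preserved by precomposition. It satisfies
$$c(E,\nabla_1)-c(E,\nabla_0)=a(\mathrm{CS}(\nabla_0,\nabla_1)).$$
Applying Lemma 8.1 to two bundles at once shows that $c$ is additive. It also shows that $c$ is multiplicative if $\check K$ has a product.

Therefore $[E]+a(\omega)\mapsto c(E)+a(\omega)$ defines a natural map $\Phi:\hat K\to\check K$. It is an isomorphism by the five lemma. Any natural map commuting with $R,I,a$ sends $[E']$ to a lift, hence sends $[E]$ to $c(E)$. So $\Phi$ is unique.

Finally, let $\check K^{-1}$ be an odd extension with a natural homomorphism $\int:\check K(M\times S^1)\to\check K^{-1}(M)$ that commutes with $R,I,a$ and kills pull-backs. Then $\int\circ\,\Phi$ factors uniquely through the quotient $\hat K^{-1}(M)$. The resulting map is an isomorphism by the five lemma. ∎

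**Orbifolds.** In setting (II), basic forms compute equivariant cohomology by Cartan's theorem. So $\hat K(M)$ is a subgroup of $\hat K_G(M)$. Theorem C identifies it with the groups of [BS2, L3], and for finite $G$ with that of [O]. For basic geometric data, (3.1) is the relation that expresses the analytic push-forward of [BS2, L3] by vector bundles. Theorem A therefore contains the Freed–Lott index theorem for compact presentable orbifolds.
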